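\documentclass[12pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\bY}{\mathbf Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{center}
\Large High Dimensional Markov Matrices:\\ The Spectral Edge and Its Outliers
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}
The second eigenvalue of a Markov matrix governs the relaxation of the chain. This paper determines it when the matrix is obtained by dividing i.i.d.\ nonnegative weights by their row sums. We prove a dimension-free moment inequality for the characteristic polynomial of a matrix with independent, exchangeable, self-normalized rows, and give two applications. For weights with mean $\theta$ and finite variance $\sigma^2$, we show that $\sqrt n|\lambda_2|\to\sigma/\theta$ in probability. For weights with tail index $\alpha\in(0,1)$, Bordenave, Caputo, Chafa\"\i\ and Piras conjectured that the support of the limiting spectrum is a disc of radius less than one. We prove this and find the radius,
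\[
r_\alpha=\min_{1\le t\le2}\Big(\frac{\Gamma(t-\alpha)}{\Gamma(t)\Gamma(1-\alpha)}\Big)^{1/t}.
\]
It equals the second moment prediction $\sqrt{1-\alpha}$ exactly when $\alpha\le\alpha_c\approx0.68$. We also identify the outliers and the limit law of $|\lambda_2|$, which is not degenerate. The weights need not have a density.

\section{Introduction}

Markov chains with very many states are a basic model for dynamics on large networks. When the network is directed, the chain is not reversible. Its transition matrix then has complex eigenvalues, and no variational formula is available for the spectral gap. We study the simplest random model of this kind. Each directed edge $(i,j)$ on $n$ states receives an independent weight $X_{ij}\ge0$ from a fixed law, and the transition probabilities are $M_{ij}=X_{ij}/\sum_kX_{ik}$. The matrix $\bM=(M_{ij})$ has the eigenvalue $\lambda_1=1$. Our task is to find where the rest of its spectrum ends.

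For light tailed weights, Goldberg and Neumann (2003) showed that the second eigenvalue $\lambda_2$ tends to zero. Chafa\"\i\ (2010) conjectured the order $n^{-1/2}$ for exponential weights. For weights with mean $\theta$, variance $\sigma^2$ and a bounded density, Bordenave, Caputo and Chafa\"\i\ (2012) proved that $\sqrt n\,\bM$ obeys the circular law of radius $\sigma/\theta$. Under a fourth moment condition they bounded $\sqrt n|\lambda_2|$ asymptotically by $2\sigma/\theta$, and they left the convergence to $\sigma/\theta$ open.

When the weights have tail index $\alpha\in(0,1)$, the row sums do not concentrate and $\bM$ is far from any matrix with independent entries. Bordenave, Caputo, Chafa\"\i\ and Piras (2017) proved, under a smoothness assumption, that the spectral distribution of $\bM$ converges to a rotation invariant law $\mu_\alpha$ on the unit disc. They conjectured that its support is a strictly smaller disc. The cavity method for sparse directed networks locates the edge at the root mean square norm of a row (Metz, Neri and Rogers, 2019), which here is $\sqrt{1-\alpha}$.

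Later work has produced upper bounds for related models. Coste (2021) and Bordenave, Qiu and Zhang (2020) bounded the second eigenvalue of sparse chains by the trace method. Bordenave, Chafa\"\i\ and Garc\'\i a-Zelada (2022) found the spectral radius of i.i.d.\ matrices with finite variance through the characteristic polynomial, and Coste (2023) carried that method to sparse Bernoulli matrices. For heavy tailed sample correlation matrices, which are Hermitian relatives of $\bM$, phase transitions of the extreme eigenvalues are studied by Lin et al.\ (2026) and Li et al.\ (2026). To our knowledge, both questions above have remained open. The second one also requires a lower bound on the spectrum in every annulus, which neither traces nor the characteristic polynomial have supplied.

Our starting point is an idea used by Gao, Han, Pan and Yang (2014) for sample correlation matrices. A self-normalized vector is exchangeable and satisfies exact constraints. These two facts determine its mixed moments, so the random denominator need not be expanded. We apply this idea to the rows of $\bM$, and to principal minors in place of quadratic forms. Interpolation then gives an $L^t$ bound for every $t\in[1,2]$, with no loss that is exponential in the size of the minors.

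There are two applications. The first settles the light tailed question, in probability, under a finite variance alone. The second proves the disc conjecture and computes the radius. Exponents $t<2$ turn out to be essential, because the prediction $\sqrt{1-\alpha}$ is false for $\alpha$ above a critical value. To show that the spectrum fills the disc, we prove a strict monotonicity property of a monomer--dimer model on the limiting tree.

Section 2 defines the spectral statistics. Section 3.1 states the general inequality and Section 3.2 the two applications. Section 4 examines the radius and Section 5 concludes. The theorems are proved in Section 6, and the supporting lemmas in Section 7.

\section{Spectral Statistics}

Let $X_{ij}$ be i.i.d., nonnegative and not constant, and let $S_i=\sum_{j\le n}X_{ij}$. Put $M_{ij}=X_{ij}/S_i$, with $M_{ij}=1/n$ if $S_i=0$. The rows of $\bM$ are i.i.d., and each is exchangeable with sum one.

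For any real matrix with unit row sums, remove one copy of the eigenvalue $\lambda_1=1$ and order the others as $|\lambda_2|\ge\dots\ge|\lambda_n|$. Write $\mu_n=n^{-1}\sum_i\delta_{\lambda_i}$. If $\one$ is the vector of ones, then $\bA=\bM-n^{-1}\one\one^T$ has eigenvalues $0,\lambda_2,\dots,\lambda_n$. Our main statistic is
\begin{equation}\label{qn}
q_n(z)=\prod_{i\ge2}(1-z\lambda_i)=\frac{\det(\bI-z\bM)}{1-z}=\sum_{k=0}^n(-z)^kD_k(\bA),
\end{equation}
where $D_k$ denotes the sum of the $k\times k$ principal minors. We consider two conditions on the weights.
\begin{enumerate}
\item[(F)] $\E X_{11}=\theta$ and $\operatorname{Var}X_{11}=\sigma^2\in(0,\infty)$.
\item[(H)] $\P(X_{11}>u)$ is regularly varying at infinity with index $-\alpha$, where $0<\alpha<1$.
\end{enumerate}
Under (F), set $a_n=\theta\sqrt n/\sigma$ and $b_n=\sqrt n$. Under (H), set $a_n=1$ and choose $b_n$ with $n\P(X_{11}>b_n)\to1$.

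Let $\xi_1>\xi_2>\cdots$ be a Poisson process on $(0,\infty)$ with intensity $\alpha x^{-1-\alpha}dx$, and let $\zeta_j=\xi_j/\sum_i\xi_i$. Under (H), a row of $\bM$ in decreasing order converges in law in $\ell^1$ to the Poisson--Dirichlet sequence $\zeta=(\zeta_j)$ (LePage, Woodroofe and Zinn, 1981). Its mean measure $\nu=\E\sum_j\delta_{\zeta_j}$ is given by Pitman and Yor (1997):
\[
\nu(dx)=\frac{x^{-1-\alpha}(1-x)^{\alpha-1}}{\Gamma(\alpha)\Gamma(1-\alpha)}\,dx,\qquad 0<x<1.
\]
Hence $m(t)=\int x^t\nu(dx)$ is infinite for $t\le\alpha$. For $t>\alpha$ it is given by the first formula below, and the second defines $r_\alpha$:
\begin{equation}\label{ralpha}
m(t)=\frac{\Gamma(t-\alpha)}{\Gamma(t)\Gamma(1-\alpha)},\qquad r_\alpha=\min_{1\le t\le2}m(t)^{1/t}.
\end{equation}
Note that $m(1)=1$ and $0<r_\alpha\le m(2)^{1/2}=\sqrt{1-\alpha}$.

Throughout, $s_1\ge\dots\ge s_n$ denote singular values and $\|\cdot\|_F$ is the Frobenius norm. The positive constants $c,C$ do not depend on $n$ and may change between lines. Convergence of analytic functions is locally uniform.

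\section{Asymptotic Theory and Two Applications}

\subsection{Asymptotic Theory}

The first theorem uses only exchangeability and the row sum constraint.

\begin{thm}\label{general}
Let $n\ge2$, and let $\bM$ be a real $n\times n$ matrix with i.i.d.\ integrable rows, each exchangeable with sum one. For $1\le t\le2$, $y\in\mathbb R$ and $1\le k\le n$,
\begin{equation}\label{moment}
\E|D_k(\bA)|^t\le2(k+1)\Big(\E\sum_{j=1}^n|M_{1j}-y|^t\Big)^k.
\end{equation}
Let $\rho_n$ be the infimum of $(\E\sum_j|M_{1j}-y|^t)^{1/t}$ over these $t$ and $y$. Then for every $r>\rho_n$,
\begin{equation}\label{jensen}
\E\prod_{i\ge2}\max\Big(1,\frac{|\lambda_i|}{r}\Big)\le\E\max_{|z|\le1/r}|q_n(z)|\le\frac{2}{(1-\rho_n/r)^2}.
\end{equation}
\end{thm}

\begin{rmk}
By Markov's inequality, the number of eigenvalues of modulus above $(1+\ep)\rho_n$ has an exponential tail. The bound is uniform in $n$ and in the law of the rows.
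\end{rmk}

\subsection{Two Applications}

\subsubsection{Weights with Finite Variance}

\begin{thm}\label{light}
Under {\rm(F)}, $\sqrt n\,|\lambda_2|\to\sigma/\theta$ in probability. Moreover, on $\{|z|<1\}$ the function $q_n(a_nz)$ converges in law to
\begin{equation}\label{gaf}
\sqrt{1-z^2}\,\exp\Big(-\sum_{k\ge1}N_k\frac{z^k}{\sqrt k}\Big),
\end{equation}
where the $N_k$ are independent real standard normal variables.
\end{thm}

\subsubsection{Weights with Infinite Mean}

The next theorem is our main result.

\begin{thm}\label{disc}
Under {\rm(H)}, $\mu_n$ converges weakly in probability to a rotation invariant law $\mu_\alpha$ that depends only on $\alpha$, and
\[
\operatorname{supp}\mu_\alpha=\{z\in\mathbb C:|z|\le r_\alpha\}.
\]
\end{thm}

To describe the eigenvalues outside this disc, let $\mathcal C_\ell$, $\ell\ge1$, be independent Poisson processes on $(0,1)^\ell$ with intensities $\nu^{\otimes\ell}/\ell$. A point $\gamma=(x_1,\dots,x_\ell)$ represents a directed cycle of length $|\gamma|=\ell$ and weight $w(\gamma)=x_1\cdots x_\ell$. Let $\mathcal Z$ consist of all roots of all the equations $\lambda^{|\gamma|}=w(\gamma)$, and put
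\[
\Lambda(r)=\sum_{\ell\ge1}\frac1\ell\,\nu^{\otimes\ell}\{x_1\cdots x_\ell>r^\ell\}.
\]

\begin{thm}\label{outliers}
Assume {\rm(H)}. For each $r>r_\alpha$, the point process of those $\lambda_i$, $i\ge2$, with $|\lambda_i|>r$ converges in law to $\mathcal Z\cap\{|\lambda|>r\}$. Furthermore $\Lambda(r_\alpha)<\infty$, and
\[
\lim_{n\to\infty}\P(|\lambda_2|\le r)=
\begin{cases}0,&r<r_\alpha,\\ e^{-\Lambda(r)},&r>r_\alpha.\end{cases}
\]
\end{thm}

\begin{rmk}
The limit law of $|\lambda_2|$ has an atom at $r_\alpha$. Also, $\Lambda(r)>0$ for every $r<1$, while $\Lambda(r)\to0$ as $r\uparrow1$. Thus the limiting gap $1-|\lambda_2|$ is positive almost surely, but it has no positive deterministic lower bound.
\end{rmk}

\section{Analysis of the Radius}

Put $\varphi=\log m$, which is strictly convex. The derivative of $\varphi(t)/t$ has the sign of $t\varphi'(t)-\varphi(t)$, a strictly increasing function. So $r_\alpha=\sqrt{1-\alpha}$ if and only if
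\[
g(\alpha):=2\varphi'(2)-\varphi(2)=2\psi(2-\alpha)-2\psi(2)-\log(1-\alpha)\le0,
\]
where $\psi$ is the digamma function. With $u=1-\alpha$ we have
\[
u\,g'(\alpha)=1-2\sum_{k\ge1}\frac{u}{(u+k)^2}.
\]
The right side increases with $\alpha$, from $3-\pi^2/3<0$ to $1$. Since $g(0)=0$ and $g(1-)=\infty$, the function $g$ has exactly one zero $\alpha_c$ in $(0,1)$. Numerically $\alpha_c\approx0.68$. Therefore
\[
r_\alpha=\sqrt{1-\alpha}\ \text{ for }\alpha\le\alpha_c,\qquad r_\alpha<\sqrt{1-\alpha}\ \text{ for }\alpha>\alpha_c.
\]
The same minimization describes the freezing of a directed polymer on a tree (Derrida and Spohn, 1988). Table 1 lists values computed from \eqref{ralpha}.

\begin{table}[h]
\centering
\caption{The radius and the second moment prediction}
\begin{tabular}{ccccc}
\hline
$\alpha$&0.5&0.8&0.9&0.99\\ \hline
$r_\alpha$&0.707&0.446&0.307&0.071\\
$\sqrt{1-\alpha}$&0.707&0.447&0.316&0.100\\ \hline
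\end{tabular}
\end{table}

As $\alpha\uparrow1$ the two quantities have different orders. Indeed, the choice $t=1+1/\log(1/u)$ gives $r_\alpha\le(e+o(1))\,u\log(1/u)$.

\section{Conclusions}

Exchangeability and the row sum constraint give an upper bound on the edge of the spectrum of a random Markov matrix. We have shown that this bound is attained for weights of finite variance and for weights of tail index below one. In the second case the spectrum fills a disc, and short cycles produce the outliers. Our limits hold in probability or in law, and we do not claim almost sure convergence. For weights of infinite variance and tail index in $[1,2]$, we prove only Theorem \ref{general}.

\section{Appendix: Proofs of the main theorems}

\subsection{Lemmas}

The first three lemmas are known.

\begin{lem}\label{iid}
Let $\sqrt n\,\bY$ have i.i.d.\ real entries from a fixed law with mean $0$ and variance $1$.

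{\rm(a) (Bordenave, Chafa\"\i\ and Garc\'\i a-Zelada, 2022.)} On $\{|z|<1\}$, $\det(\bI-z\bY)$ converges in law to \eqref{gaf}.

{\rm(b) (See Bordenave and Chafa\"\i, 2012.)} For each $z$, the empirical singular value law of $\bY-z\bI$ converges almost surely to a deterministic law $L_z$. The integral $\int\log s\,L_z(ds)$ is the mean of $\log|z-w|$ over $w$ in the unit disc.
\end{lem}

\begin{lem}[Hermitization; Bordenave and Chafa\"\i, 2012, Section 4]\label{herm}
Let $\mathbf N_n$ be random $n\times n$ matrices. Suppose that for almost every $z$ the empirical singular value law of $\mathbf N_n-z\bI$ converges in probability to a deterministic $L_z$, and that $\log$ is uniformly integrable for these laws in probability. Then the spectral distribution of $\mathbf N_n$ converges in probability to a law $\mu$, and $\int\log|z-w|\,\mu(dw)=\int\log s\,L_z(ds)$ for almost every $z$.
\end{lem}

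\begin{lem}\label{classic}
{\rm(a) (Rogozin, 1961.)} Consider a sum of independent real variables, $k$ of which give mass at most $1-p$ to every interval of length $\delta$. Then the sum gives mass at most $C/\sqrt{pk}$ to every such interval.

{\rm(b) (Talagrand, 1995.)} A convex $1$-Lipschitz function of independent uniform signs differs from its median by more than $y$ with probability at most $4e^{-y^2/16}$.
\end{lem}

Lemmas \ref{ui}--\ref{div} are proved in Section 7.

\begin{lem}\label{ui}
Under {\rm(F)} or {\rm(H)}, for every $z\ne1$, the sequence $n^{-1}\sum_j\log^2s_j(a_n\bM-z\bI)$ is bounded in probability.
\end{lem}

Next we describe the local limit of $\bM$ under (H). It is a form of the tree introduced by Bordenave, Caputo, Chafa\"\i\ and Piras (2017). Define a $\sigma$-finite measure $Q$ by
\[
\int f(x,\zeta')\,dQ=\E\sum_jf\big(\zeta_j,(\zeta_i)_{i\ne j}\big).
\]
Grow a weighted directed tree from a root $o$ by the following rules, with all choices independent.
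\begin{enumerate}
\item The root, and each vertex created as the head of an edge, sends edges to new vertices. Their weights are a copy of $\zeta$.
\item Each vertex $v$ carries a Poisson process of intensity $Q$. A point $(x,\zeta')$ creates a vertex $u$, an edge $u\to v$ of weight $x$, and edges from $u$ to new vertices with weights $\zeta'$.
\end{enumerate}
Fix $r>0$ and split each vertex $v$ into $v^+$ and $v^-$. Join $v^+$ to $v^-$ by a \emph{diagonal} edge of activity $\omega=r^2$. For each edge $u\to v$ of weight $x$, join $u^+$ to $v^-$ by an edge of activity $\omega=x^2$. The result is a bipartite tree in which the activities at each vertex are summable. For any nonnegative function $f$ of this tree with a marked edge,
\begin{equation}\label{mtp}
\E\sum_{e\ni o^+}f(e)=\E\sum_{e\ni o^-}f(e).
\end{equation}
Indeed, the diagonal edge occurs on both sides. For the other edges, use the definition of $Q$ on the left and Mecke's formula on the right. Both give an edge whose tail has its weights drawn from $Q$, whose head has a copy of $\zeta$, and whose endpoints carry independent Poisson processes.

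For $\eta>0$, consider the monomer--dimer recursion of Heilmann and Lieb (1972):
\begin{equation}\label{rec}
h_{a\to b}=\Big(\eta+\sum_{c\sim a,\ c\ne b}\omega_{ac}h_{c\to a}\Big)^{-1},\qquad a\sim b.
\end{equation}
Given a solution, put $Z_a=\eta+\sum_{c\sim a}\omega_{ac}h_{c\to a}$. For $e=\{a,b\}$ we have $Z_ah_{a\to b}=1+\omega_eh_{a\to b}h_{b\to a}$. It follows that
\begin{equation}\label{pe}
p_e:=\frac{\omega_eh_{b\to a}}{Z_a}=\frac{\omega_eh_{a\to b}}{Z_b},\qquad
p_e(1-p_e)=\frac{\omega_e}{Z_aZ_b},\qquad \frac\eta{Z_a}+\sum_{e\ni a}p_e=1.
\end{equation}
Let $p_*$ be the value on the diagonal edge of the root, and let $\Theta(r,\eta)=\E p_*$.

\begin{lem}\label{limit}
Almost surely \eqref{rec} has a unique nonnegative solution, and $h_{a\to b}$ is a function of the subtree on the side of $a$. Under {\rm(H)}, for $|z|=r>0$, the empirical singular value law of $\bM-z\bI$ converges in probability to a law $L_r$ that depends only on $\alpha$ and $r$. The function $F(r,\eta)=\frac12\int\log(s^2+\eta^2)L_r(ds)$ is finite and satisfies
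\begin{equation}\label{slope}
F(r_2,\eta)-F(r_1,\eta)=\int_{r_1}^{r_2}\Theta(r,\eta)\,\frac{dr}r.
\end{equation}
\end{lem}

Write $U=1/h_{o^+\to o^-}$, $V=1/h_{o^-\to o^+}$ and $h=1/Z_{o^-}$. Then
\begin{equation}\label{root}
h=\frac1{V+r^2/U},\qquad p_*=\frac{r^2}{r^2+UV},\qquad hV=1-p_*.
\end{equation}
The construction of the tree gives
\begin{equation}\label{rde}
U=\eta+\sum_j\zeta_j^2h_j,\qquad
V=\eta+\sum_{u\to o}\frac{x_u^2}{\eta+\sum_j(\zeta'_{uj})^2h_{uj}+r^2/V_u}.
\end{equation}
Here $\{(x_u,\zeta'_u)\}$ is Poisson with intensity $Q$, the $h_j$ and $h_{uj}$ are copies of $h$, and the $V_u$ are copies of $V$. All these objects and $\zeta$ are independent. The same statements hold jointly for two values of $r$ on the same tree.

\begin{lem}\label{tight}
Let $0<r<r_\alpha$. There are numbers $\kappa_\eta>0$ such that, as $\eta\downarrow0$, the variables $\log(U/\kappa_\eta)$, $\log(h/\kappa_\eta)$ and $\log(\kappa_\eta V)$ are bounded in probability.
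\end{lem}

The last lemma quantifies the concavity of the Bethe entropy found by Vontobel (2013).

\begin{lem}\label{div}
Let $p,p'$ be probability vectors on a countable set, with entries in $(0,1)$. For any two distinct indices $f,g$,
\[
\mathcal D(p,p'):=\sum_e(p'_e-p_e)\log\frac{p'_e(1-p'_e)}{p_e(1-p_e)}\ \ge\ \frac12(1-p_f-p_g)(p'_fp_g-p'_gp_f)^2.
\]
\end{lem}

\subsection{Proof of Theorem \ref{general}}

By exchangeability we may write $M_{i,\pi_i(a)}=w_{ia}$, where $(w_{ia})$ is a copy of $\bM$ and the $\pi_i$ are independent uniform permutations, independent of $w$. Put $\epsilon_i(a,j)=1\{\pi_i(a)=j\}-1/n$. These centered variables sum to zero in $a$ and in $j$. Since $\sum_aw_{ia}=1$,
\begin{equation}\label{repr}
A_{ij}=\sum_a(w_{ia}-y)\,\epsilon_i(a,j).
\end{equation}
As in the proof of Lemma 6 of Gao et al.\ (2014), the constraints and exchangeability determine all covariances from the variance $(n-1)/n^2$. With the projection $\Pi=\bI-n^{-1}\one\one^T$, the result is
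\begin{equation}\label{cov}
\E\,\epsilon_i(a,j)\epsilon_i(b,l)=\frac{\Pi_{ab}\Pi_{jl}}{n-1}.
\end{equation}

For a set $K$ of $k$ rows and $\mathbf a\in\{1,\dots,n\}^K$, let $\Delta(K,\mathbf a)=\det(\epsilon_i(a_i,j))_{i,j\in K}$. Define a linear map from complex arrays to random variables by
\[
Tf=\sum_{K,\mathbf a}f(K,\mathbf a)\Delta(K,\mathbf a).
\]

\textbf{Step 1: the $L^2$ bound.} Terms with different $K$ are orthogonal, because each determinant is linear in each of its independent centered rows. Fix $K$. By \eqref{cov}, the covariance matrix of the products $\prod_{i\in K}\epsilon_i(a_i,j_i)$ is a tensor power of norm $(n-1)^{-k}$. In the expansion of $\sum_{\mathbf a}f\Delta$ in these products, the coefficient vector has squared norm $k!\sum_{\mathbf a}|f|^2$. Thus
\[
\E|Tf|^2\le k!\,(n-1)^{-k}\sum|f|^2.
\]

\textbf{Step 2: the $L^1$ bound.} Each row in $\Delta$ is an indicator row minus a constant row. Expand by multilinearity. Determinants with two constant rows vanish, so only $k+1$ terms remain. Each is bounded in modulus by the permanent of a nonnegative matrix with independent rows and entries of mean $1/n$. Thus
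\[
\E|Tf|\le(k+1)\,k!\,n^{-k}\sum|f|.
\]

\textbf{Step 3: interpolation.} Give each pair $(K,\mathbf a)$ the mass $k!(n-1)^{-k}$. Then $T$ has norm at most $k+1$ on $L^1$ and at most $1$ on $L^2$. The Riesz--Thorin theorem gives
\[
\E|Tf|^t\le(k+1)\,k!\,(n-1)^{-k}\sum|f|^t,\qquad1\le t\le2.
\]
By \eqref{repr}, $D_k(\bA)=Tf$ with $f(K,\mathbf a)=\prod_{i\in K}(w_{ia_i}-y)$. Apply the last bound conditionally on $w$ and then average. Since $k!\binom nk\le2(n-1)^k$, this proves \eqref{moment}.

In particular $\E|D_k(\bA)|\le2(k+1)\rho_n^k$. Summing in \eqref{qn} gives the second inequality in \eqref{jensen}. The first is Jensen's formula. \qed

\subsection{Proof of Theorem \ref{light}}

Let $Y_{ij}=(X_{ij}-\theta)/(\sigma\sqrt n)$ and $\widehat\bA=a_n\bA$. The weights are nonnegative, so $\P(S_1<n\theta/2)\le e^{-cn}$. Outside this event $nM_{11}\le2X_{11}/\theta$, and always $nM_{11}\le n$. By the law of large numbers, $nM_{11}\to X_{11}/\theta$ in $L^2$. Equivalently,
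\begin{equation}\label{close}
n\,\E(\widehat A_{11}-Y_{11})^2\to0.
\end{equation}
Taking $t=2$ and $y=1/n$ shows that $\limsup a_n\rho_n\le1$. By \eqref{jensen} and Montel's theorem, the functions $q_n(a_nz)$ are tight on $\{|z|<1\}$.

Fix $k$. The differences of principal minors $\det\widehat\bA_K-\det\bY_K$, $|K|=k$, are orthogonal, since each is centered in every row of $K$. Each is a signed sum of $k!$ differences of products over independent rows. By \eqref{close}, its second moment is $o(n^{-k})$. Hence $D_k(\widehat\bA)-D_k(\bY)\to0$ in $L^2$, and Lemma \ref{iid}(a) identifies the limit of $q_n(a_nz)$ as \eqref{gaf}. This limit has no zeros in the open unit disc. Therefore $\P(a_n|\lambda_2|>1+\ep)\to0$ for every $\ep>0$.

For the lower bound, $a_n\bM-\widehat\bA$ has rank one, and $n^{-1}\E\|\widehat\bA-\bY\|_F^2\to0$ by \eqref{close}. So $a_n\bM-z\bI$ and $\bY-z\bI$ have the same limiting singular value law. By Lemmas \ref{iid}(b), \ref{herm} and \ref{ui}, the spectral distribution of $a_n\bM$ converges to the uniform law on the unit disc. Hence $\P(a_n|\lambda_2|<1-\ep)\to0$. \qed

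\subsection{Proof of Theorem \ref{disc}}

\textbf{Step 1: convergence and the outer bound.} Lemmas \ref{herm}, \ref{ui} and \ref{limit} show that $\mu_n$ converges to a law $\mu_\alpha$ whose logarithmic potential is radial. So $\mu_\alpha$ is rotation invariant, and for almost every $r$,
\begin{equation}\label{pot}
\lim_{\eta\downarrow0}F(r,\eta)=\int\log\max(r,|w|)\,\mu_\alpha(dw).
\end{equation}
For $t\ge1$, bounded convergence gives $\E\sum_jM_{1j}^t\to m(t)$. Thus $\limsup\rho_n\le r_\alpha$. By \eqref{jensen}, the number of eigenvalues outside any larger disc is bounded in probability. Hence $\mu_\alpha\{|w|>r_\alpha\}=0$.

It remains to show that every annulus inside the disc has positive mass.

\textbf{Step 2: a monotonicity inequality.} Fix $r<r'$ and $\eta>0$. Solve \eqref{rec} for both radii on the same tree, and use primes for $r'$. Put $\delta_e=p'_e-p_e$ and $\ell_a=\log(Z'_a/Z_a)$. By \eqref{pe}, for $e=\{a,b\}$,
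\begin{equation}\label{edge}
\log\frac{p'_e(1-p'_e)}{p_e(1-p_e)}=2\log\frac{r'}r\cdot1\{e\text{ is diagonal}\}-\ell_a-\ell_b,
\end{equation}
and for each vertex $a$,
\[
R_a:=\ell_a\sum_{e\ni a}\delta_e=\Big(\frac\eta{Z_a}-\frac\eta{Z'_a}\Big)\log\frac{Z'_a}{Z_a}\ge0.
\]
Multiply \eqref{edge} by $\delta_e$, sum over $e\ni o^+$ and take expectations. Use \eqref{mtp} for the term belonging to the other endpoint of $e$. This is legitimate because $\sum_{e\ni a}|\delta_e|\le2$, and because $\ell_{o^\pm}$ is integrable: the variables $Z_{o^\pm},Z'_{o^\pm}$ are at least $\eta$ and have finite means. We obtain
\[
\E\sum_{e\ni o^+}\delta_e\log\frac{p'_e(1-p'_e)}{p_e(1-p_e)}
=2\log\frac{r'}r\,\big(\Theta(r',\eta)-\Theta(r,\eta)\big)-\E R_{o^+}-\E R_{o^-}.
\]
Complete $(p_e)_{e\ni o^+}$ to a probability vector $p$ by adding $p_0=\eta/Z_{o^+}$, and define $p'$ likewise. The extra term in $\mathcal D(p,p')$ is
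\[
R_{o^+}+(p'_0-p_0)\log\frac{1-p'_0}{1-p_0}\le R_{o^+}.
\]
Consequently
\begin{equation}\label{mono}
\E\,\mathcal D(p,p')\le2\log\frac{r'}r\,\big(\Theta(r',\eta)-\Theta(r,\eta)\big).
\end{equation}
By Lemma \ref{div}, it follows that $\Theta(\cdot,\eta)$ is nondecreasing.

\textbf{Step 3: the consequence of an empty annulus.} Suppose that $\mu_\alpha\{|w|\in J\}=0$ for a nonempty open interval $J\subset(0,r_\alpha)$. Then the right side of \eqref{pot} is affine in $\log r$ on $J$. Choose $r_1<r<r'<r_2$ in $J$ at which \eqref{pot} holds. By \eqref{slope} and monotonicity,
\begin{equation}\label{flat}
0\le\Theta(r',\eta)-\Theta(r,\eta)\le\frac{F(r_2,\eta)-F(r',\eta)}{\log(r_2/r')}-\frac{F(r,\eta)-F(r_1,\eta)}{\log(r/r_1)}\longrightarrow0
\end{equation}
as $\eta\downarrow0$. So $\mathcal D(p,p')\to0$ in probability, by \eqref{mono}.

The entries of $p$ on the non-diagonal edges are $p_j=\zeta_j^2h_j/(U+r^2/V)$, $j\ge1$. By Lemma \ref{tight}, $p_*,p_1,p_2$ and their primed versions are bounded away from zero in probability. Apply Lemma \ref{div} with the indices $*$ and $1$, noting that $1-p_*-p_1\ge p_2$. It gives $(p'_1/p'_*)/(p_1/p_*)\to1$ in probability. Since $p_1/p_*=\zeta_1^2h_1V/r^2$, this says that
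\begin{equation}\label{ratio}
\frac{h'_1}{h_1}\cdot\frac{V'}V\longrightarrow\Big(\frac{r'}r\Big)^2\quad\text{in probability}.
\end{equation}

\textbf{Step 4: the contradiction.} The two factors in \eqref{ratio} are independent. Conditioning on a suitable value of the second factor, we find numbers $d_\eta>0$ with $h'_1/(d_\eta h_1)\to1$ in probability. Then $d_\eta V'/V\to(r'/r)^2$. The pair $(h,h')$ has the same law as $(h_1,h'_1)$, so $h'/(d_\eta h)\to1$ as well. By \eqref{root},
\[
\frac{1-p'_*}{1-p_*}=\frac{h'V'}{hV}\longrightarrow\Big(\frac{r'}r\Big)^2\quad\text{in probability}.
\]
Bounded convergence now yields
\[
1-\Theta(r',\eta)-(r'/r)^2\big(1-\Theta(r,\eta)\big)\to0.
\]
Together with \eqref{flat}, this forces $\Theta(r,\eta)\to1$, that is, $UV\to0$ in probability. This contradicts Lemma \ref{tight}.

Every annulus in the disc therefore has positive mass, and rotation invariance completes the proof. \qed

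\subsection{Proof of Theorem \ref{outliers}}

We follow the scheme that Coste (2023) used for Bernoulli matrices. By \eqref{jensen}, $q_n$ is tight on $\{|z|<1/r_\alpha\}$. It suffices to find the limits of its coefficients and the zeros of the limit.

\textbf{Step 1: the coefficients.} Let $\bM^\ep$ retain only the entries of $\bM$ that exceed $\ep$. Expand the minors and use the independence of the rows. This gives
\begin{equation}\label{trunc}
\E|D_k(\bM)-D_k(\bM^\ep)|\le1-(n\E M^\ep_{11})^k\le k\int_0^\ep x\,\nu(dx)+o(1).
\end{equation}
The polynomial $\det(\bI-z\bM^\ep)$ is the sum, over families of vertex-disjoint directed cycles in the graph of $\bM^\ep$, of the products $\prod_\gamma(-w(\gamma)z^{|\gamma|})$.

A row has at most $1/\ep$ entries above $\ep$, and they are placed uniformly. So any $d$ given edges are all present with probability at most $(\ep n)^{-d}$. A union of distinct cycles, two of which meet, has more edges than vertices. For bounded total length, the expected number of such unions is therefore $O(1/n)$.

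Disjoint cycles use distinct rows, so their edge weights are independent. Also $n\P(M_{11}\in\cdot)\to\nu$ weakly on $(\ep,1]$, and there are $(1+o(1))n^\ell/\ell$ possible cycles of length $\ell$. By the method of factorial moments, the weights of the cycles of lengths $\ell\le k$ converge jointly to the weights of the points of $\mathcal C_\ell\cap(\ep,1)^\ell$. These cycles are disjoint with probability tending to one.

The sum $W_\ell=\sum_{\gamma\in\mathcal C_\ell}w(\gamma)$ has mean $1/\ell$. So we may let $\ep\downarrow0$, using \eqref{trunc}. The coefficients of $q_n$ converge jointly to those of
\begin{equation}\label{q}
q(z)=\frac{\prod_\gamma(1-w(\gamma)z^{|\gamma|})}{1-z}
=e^{-\sum_\ell(W_\ell-1/\ell)z^\ell}\prod_\gamma\big(1-w(\gamma)z^{|\gamma|}\big)e^{w(\gamma)z^{|\gamma|}},
\end{equation}
where both expressions converge absolutely for $|z|<1$.

\textbf{Step 2: the zeros.} Let $t$ attain the minimum in \eqref{ralpha}, so that $\int w^t\,d\nu^{\otimes\ell}=r_\alpha^{t\ell}$. Split $W_\ell$ at $w=r_\alpha^\ell$. The small weights contribute a variance of at most $r_\alpha^{2\ell}$, and the large weights a mean of at most $r_\alpha^\ell$. Thus $\E|W_\ell-1/\ell|\le3r_\alpha^\ell$.

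For $R<1/r_\alpha$ we also have $\E\sum_\gamma(w(\gamma)R^{|\gamma|})^t<\infty$. Since $t\le2$, the sum $\sum_\gamma(w(\gamma)R^{|\gamma|})^2$ is finite almost surely. Hence the last expression in \eqref{q} converges on $\{|z|<1/r_\alpha\}$, and it vanishes only where one of its factors does. So $q_n\to q$ in law on this disc. A fixed circle contains no zero of $q$ almost surely. Hurwitz's theorem now gives the convergence of the outliers, and with it the limit $e^{-\Lambda(r)}$ for $r>r_\alpha$. The limit for $r<r_\alpha$ follows from Theorem \ref{disc}.

\textbf{Step 3: finiteness of $\Lambda(r_\alpha)$.} Let $x_1,x_2,\dots$ be i.i.d.\ with law $(x/r_\alpha)^t\nu(dx)$, and put $\Sigma_\ell=\sum_{i\le\ell}\log(x_i/r_\alpha)$. By Lemma \ref{classic}(a),
\[
\nu^{\otimes\ell}\{w>r_\alpha^\ell\}=\E\big[e^{-t\Sigma_\ell};\Sigma_\ell>0\big]\le\sum_{j\ge0}e^{-j}\,\P(j<\Sigma_\ell\le j+1)\le\frac C{\sqrt\ell}.
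\]
Therefore $\Lambda(r_\alpha)\le C\sum_\ell\ell^{-3/2}<\infty$. \qed

\section{Supplementary: Proofs of the Lemmas}

\subsection{Proof of Lemma \ref{ui}}

We adapt the net and distance arguments of Rudelson and Vershynin (2008), Tao and Vu (2010) and Bordenave and Chafa\"\i\ (2012) to a shift that depends on the rows. Put $z_n=z/a_n$, $\mathbf S=\operatorname{diag}(S_i)$ and $\bB=\mathbf X-z_n\mathbf S$. For large $n$, the number $z_n$ is bounded and bounded away from $1$. The rows of $\bB$ are independent, and
\begin{equation}\label{row}
(\bB v)_i=\sum_jX_{ij}(v_j-z_nv_i).
\end{equation}

\textbf{Step 1: the smallest singular value.} Choose $\delta_0,p>0$ with $\P(|X_{11}-y|\le\delta_0)\le1-p$ for all $y\in\mathbb C$. Choose $N\ge1$ such that $\|\bB\|\le n^N$ with probability tending to one. Let $k=\lfloor c_0n/\log n\rfloor$, and call a vector sparse if it has at most $k$ nonzero coordinates. Let $\bB^{(i)}$ be $\bB$ without row $i$.

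Fix a unit vector $v$ and a row $l$, and put $y=v-z_nv_l\one$. Then $v=y+z_ny_l\one/(1-z_n)$, so $\|y\|_\infty\ge c/\sqrt n$. By \eqref{row}, each of the independent coordinates of $\bB v$ has modulus at least $c/\sqrt n$ with probability at least $p$. Hence $\P(\|\bB^{(i)}v\|\le2c_1)\le e^{-c_2n}$ for suitable constants $c_1,c_2\in(0,1)$. The same bound holds for $\|u^T\bB\|$ when $u$ is a sparse unit vector. In that case we use the independent coordinates $\sum_lu_lX_{lj}$ with $j$ outside the support of $u$.

Both the sparse unit vectors and the unit vectors that are sparse up to a multiple of $\one$ have $c_1n^{-N}$-nets of size at most $\binom nk(3n^N/c_1)^{2k+2}$. This is at most $e^{c_2n/2}$ if $c_0$ is small. So with probability tending to one, the following all hold:
\begin{itemize}
\item $\|\bB\|\le n^N$;
\item $\|u^T\bB\|\ge c_1\|u\|$ for all sparse $u$;
\item $\|\bB^{(i)}v\|\ge c_1\|v\|$ for all $i$ and all $v$ that are sparse up to a multiple of $\one$.
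\end{itemize}
Call this event $\mathcal G$, and put $\delta=c_1n^{-N-1/2}/4$.

Let $v^{(i)}$ be a unit null vector of $\bB^{(i)}$, chosen independently of row $i$. Let $\mathcal G_i$ be the event that $v^{(i)}-z_nv_i^{(i)}\one$ has at least $k$ coordinates of modulus at least $\delta$. Then $\mathcal G\subset\mathcal G_i$. Otherwise, erasing the small coordinates would move $v^{(i)}$ by at most $\delta\sqrt n$ and contradict the third property. In the same way, on $\mathcal G$ every unit $u$ with $\|u^T\bB\|<c_1/2$ has at least $k$ coordinates of modulus at least $\delta$.

Let $d_i=|(\bB v^{(i)})_i|$. Apply Lemma \ref{classic}(a) to the real or the imaginary part of \eqref{row}, conditionally on the other rows. This gives $\P(d_i\le\delta,\ \mathcal G_i)\le C/\sqrt k$. On the other hand,
\[
|u_i|\,d_i=|u^T\bB v^{(i)}|\le\|u^T\bB\|.
\]
So on $\mathcal G\cap\{s_n(\bB)\le\delta^2\}$, at least $k$ indices satisfy $d_i\le\delta$. By Markov's inequality,
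\begin{equation}\label{least}
\P(s_n(\bB)\le\delta^2)\le Cnk^{-3/2}+o(1)\to0.
\end{equation}

\textbf{Step 2: distances to subspaces.} Let $\mathcal W\subset\mathbb C^n$ be a fixed subspace of codimension at least $d$. Let $\mathbf P$ be the projection onto $\mathcal W^\perp$, and let $\varrho$ be the distance from a row of $\mathbf X$ to $\mathcal W$. For $u>0$ put $\chi(u)=\P(u<|X_{11}-X_{12}|\le2u)$.

Generate each entry of the row by drawing two independent weights and selecting one with a uniform sign. Let $T$ be the set of coordinates where the two weights differ by an amount in $(u,2u]$. By Chernoff's bound, $\sum_{j\in T}P_{jj}\ge d\chi(u)/2$ outside an event of probability $e^{-d\chi(u)/8}$. Condition on everything except the signs in $T$. Then $\varrho$ is a convex $u$-Lipschitz function of these signs, with second moment at least $\frac14u^2\sum_{j\in T}P_{jj}$. Lemma \ref{classic}(b) yields
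\[
\P\Big(\varrho\le\tfrac18u\sqrt{d\chi(u)}\Big)\le Ce^{-cd\chi(u)}.
\]
Under (F), fix $u$ with $\chi(u)>0$ and put $\beta=1/2$. Under (H), take $u=b_j$ and put $\beta=2/\alpha$. Regular variation gives $\chi(b_j)\ge c/j$ and $b_j\ge cb_n(j/n)^\beta$ for large $j\le n$. In both cases,
\begin{equation}\label{dist}
\P\big(\varrho\le cb_n(j/n)^\beta\big)\le Ce^{-cd/j},\qquad\sqrt n\le j\le d.
\end{equation}
Summing over dyadic values of $d/j$, we get
\[
\E\big[\varrho^{-2};\ \varrho>cb_nn^{-\beta/2}\big]\le Cb_n^{-2}(n/d)^{2\beta}.
\]

\textbf{Step 3: the other singular values.} Let $n^{3/4}\le d<n/2$, and let $\bB'$ consist of the first $n-d$ rows of $\bB$. Let $\varrho_{i,d}$ be the distance from row $i$ of $\mathbf X$ to the span of the other rows of $\bB'$ and the $i$th coordinate vector. This span is independent of row $i$ and has codimension at least $d$. Moreover, $\varrho_{i,d}$ is at most the distance from row $i$ of $\bB'$ to the span of its other rows. Interlacing and the negative second moment identity of Tao and Vu (2010) give
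\[
d\,s_{n-2d}(\bB)^{-2}\le\sum_{j\le n-d}s_j(\bB')^{-2}\le\sum_{i\le n-d}\varrho_{i,d}^{-2}.
\]
By \eqref{dist}, the event $\mathcal G'$ that all $\varrho_{i,d}$ exceed $cb_nn^{-\beta/2}$ has probability tending to one. By Step 2,
\[
\E\big[s_{n-2d}(\bB/b_n)^{-2};\mathcal G'\big]\le C(n/d)^{2\beta+1}.
\]
Jensen's inequality then bounds $\E[s_{n-2d}(\bB/b_n)^{-1/(2\beta+1)};\mathcal G']$ by $C\sqrt{n/d}$. Sum over $d$, and use \eqref{least} for the last $O(n^{3/4})$ singular values. It follows that $n^{-1}\sum_j\log_-^2s_j(\bB/b_n)$ is bounded in probability.

With probability tending to one, all $S_i$ are positive, and $\bB/b_n=\widetilde{\mathbf S}(a_n\bM-z\bI)$ with $\widetilde{\mathbf S}=\mathbf S/(a_nb_n)$. For $0\le d<n/2$, the product inequality for singular values gives
\[
\log_-s_{n-2d}(a_n\bM-z\bI)\le\log_-s_{n-d}(\bB/b_n)+\log_+s_{d+1}(\widetilde{\mathbf S}).
\]
Here $\E\log_+^2\widetilde S_{11}$ is bounded. Under (F) this holds because $\E\widetilde S_{11}=\sigma$. Under (H), Karamata's theorem and Potter's bounds give $\P(S_1>ub_n)\le Cu^{-\alpha/2}$ for $u\ge1$. This controls the negative parts of the logarithms. The positive parts are controlled by $n^{-1}\E\|a_n\bM\|_F^2\le C$, which is clear under (H) and follows from \eqref{close} under (F). \qed

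\subsection{Proof of Lemma \ref{limit}}

\textbf{Step 1: uniqueness.} We use a mass transport argument, as in Bordenave, Lelarge and Salez (2013). The map in \eqref{rec} reverses order. Iterate it starting from zero. The even iterates increase to a limit $\underline h$, the odd iterates decrease to a limit $\overline h\le1/\eta$, and every nonnegative solution lies between them. The map exchanges $\underline h$ and $\overline h$. Define $\underline Z\le\overline Z$ from these two families. For $e=\{a,b\}$,
\[
\frac{\omega_e\underline h_{b\to a}}{\underline Z_a}=\frac{\omega_e\overline h_{a\to b}\underline h_{b\to a}}{1+\omega_e\overline h_{a\to b}\underline h_{b\to a}}=\frac{\omega_e\overline h_{a\to b}}{\overline Z_b}.
\]
The left side sums over $b$ to $1-\eta/\underline Z_a$. The right side sums over $a$ to $1-\eta/\overline Z_b$. Applying \eqref{mtp} in both directions gives
\[
\E\big(1/\underline Z_{o^+}+1/\underline Z_{o^-}\big)=\E\big(1/\overline Z_{o^+}+1/\overline Z_{o^-}\big).
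\]
So $\underline Z=\overline Z$ at $o^\pm$ almost surely. All activities are positive. The recursion therefore gives $\underline h=\overline h$, first on the edges directed toward the root and then on all edges. Each iterate of $h_{a\to b}$ depends only on the subtree on the side of $a$, and so does the limit.

\textbf{Step 2: truncated matrices.} Fix a small $\ep>0$. Explore the graph of the entries above $\ep$ from vertex $1$, along edges of both directions. The rows are independent and place their values uniformly. So an unexplored row has such an entry in a given column with probability $(\nu(\ep,1)+o(1))/n$. Given this, that entry and the rest of the row converge in law to the normalized restriction of $Q$ to $\{x>\ep\}$. Excluding boundedly many columns does not affect these limits. In boundedly many steps, a new edge reaches a vertex already seen with probability $O(1/n)$. Hence each neighborhood of fixed radius converges in law to the corresponding neighborhood in the tree, restricted to weights above $\ep$.

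In both the matrix and the tree, delete the edges of weight at most $\ep$. Then delete all edges into a vertex that still has more than $\ep^{-2}$ incoming edges. Call the resulting matrix $\widetilde\bM$. The mean number of incoming edges after the first deletion is at most $1/\ep$. So Markov's inequality and the independence of the rows give
\begin{equation}\label{frob}
n^{-1}\E\|\bM-\widetilde\bM\|_F^2\le C\ep.
\end{equation}
Let
\[
\bH=\begin{pmatrix}0&\bM-z\bI\\(\bM-z\bI)^*&0\end{pmatrix},\qquad\mathbf G=(\bH-i\eta)^{-1},
\]
with rows and columns indexed by the $v^+$ and the $v^-$. Define $\widetilde\bH$ and $\widetilde{\mathbf G}$ in the same way from $\widetilde\bM$, and also on the truncated tree. These truncated operators have norms bounded independently of $n$, so their resolvents are uniform limits of the same polynomials. Therefore the entries of $\widetilde{\mathbf G}$ indexed by $1^\pm$ converge in law to those on the tree indexed by $o^\pm$.

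On the truncated tree, let $i\tilde h_{a\to b}$ be the diagonal resolvent entry at $a$ of the subtree on the side of $a$. Since the tree is bipartite, $\tilde h_{a\to b}>0$. Schur's formula shows that $\tilde h$ solves \eqref{rec} with the truncated activities, and that
\[
\widetilde G_{aa}=i/\widetilde Z_a,\qquad\widetilde H_{ba}\widetilde G_{ab}=\tilde p_{\{a,b\}}.
\]

\textbf{Step 3: removing the truncation.} Let $\ep\downarrow0$ along powers of $1/2$. Almost surely each edge of the tree is eventually retained. The solution $\tilde h$ lies between any two consecutive iterates of its recursion. By dominated convergence, each such iterate tends to its untruncated version. Step 1 then gives $\tilde h\to h$.

For the matrices, we have $\|\mathbf G-\widetilde{\mathbf G}\|_F\le\eta^{-2}\|\bH-\widetilde\bH\|_F$. Combining this with \eqref{frob} and Step 2,
\[
\frac1n\E\sum_v\operatorname{Im}G_{v^-v^-}\to\E h,\qquad
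-\frac1n\E\sum_v\big(zG_{v^-v^+}+\bar zG_{v^+v^-}\big)\to2\Theta(r,\eta).
\]
The first quantity is the integral of $\eta/(s^2+\eta^2)$ against the mean singular value law of $\bM-z\bI$. These laws have bounded second moments, so they converge to a law $L_r$ with finite second moment. Changing one row changes the empirical distribution function by at most $1/n$. The martingale decomposition over rows then bounds its variance by $1/n$, which gives convergence in probability.

The second quantity equals $r\partial_r$ of $n^{-1}\E\log\det((\bM-z\bI)^*(\bM-z\bI)+\eta^2)$, with $\arg z$ fixed. It is bounded by $2r/\eta$. Integrating against $dr/(2r)$ and letting $n\to\infty$ proves \eqref{slope}. \qed

\subsection{Proof of Lemma \ref{tight}}

Let $\tau=(\E h^{\alpha/2})^{2/\alpha}\le1/\eta$ and $\kappa=\kappa_\eta=\tau+\eta$. By the mapping theorem for Poisson processes,
\begin{equation}\label{stable}
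\tau^{-1}\sum_j\xi_j^2h_j\ \text{ has the law of }\ \Xi:=\sum_j\xi_j^2.
\end{equation}
The variable $\Xi$ is positive stable, so it has all negative moments. Since $U=\eta+\sum_j\xi_j^2h_j/(\sum_j\xi_j)^2$, it follows that $\log(U/\kappa)$ is bounded in probability.

\textbf{Step 1: $\kappa V$ is bounded above.} Use $\kappa/(\eta+y)\le1+\tau/y$ in \eqref{rde} to get
\[
\kappa V\le1+\eta^2+\sum_ux_u^2+\sum_u\frac{\tau x_u^2}{\sum_j(\zeta'_{uj})^2h_{uj}}.
\]
The first sum has mean $1-\alpha$. The terms of the second sum form a Poisson process. By the definition of $Q$, Mecke's formula and \eqref{stable}, the mean number of terms above $y$ is
\[
\E\,\#\Big\{j:\ \tau\xi_j^2>y\sum_{i\ne j}\xi_i^2h_i\Big\}=y^{-\alpha/2}\,\E\,\Xi^{-\alpha/2}.
\]
So the second sum is finite, and its law does not depend on $\eta$. Thus $\kappa V$ is bounded in probability. Since $h/\kappa=(\kappa V+r^2\kappa/U)^{-1}$, the variable $\log(h/\kappa)$ is also bounded in probability.

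\textbf{Step 2: $\kappa V$ does not tend to zero.} This is the step that uses $r<r_\alpha$. The criterion we reach is the one found by Durrett and Liggett (1983) for fixed points of the smoothing transform. We prove it directly for supersolutions.

Suppose that $\kappa V\to0$ in probability along a sequence $\eta\downarrow0$. Along a subsequence, $U/\kappa$ converges in law to a variable $U_0\in(0,\infty)$. Then $h/\kappa$ converges in law to $U_0/r^2$. Put $\phi(u)=1-\E e^{-uU_0}$. Keeping only the terms with $\zeta_j>\ep$ in \eqref{rde}, we obtain
\[
\phi(u)\ge1-\E\prod_{j:\zeta_j>\ep}\big(1-\phi(u\zeta_j^2/r^2)\big).
\]
The product has at most $1/\ep$ factors, and $\phi(0+)=0$. Hence there is a $y_0$ such that
\begin{equation}\label{super}
\phi(u)\ge(1-\ep)\int_\ep^1\phi(ux^2/r^2)\,\nu(dx),\qquad0<u\le e^{y_0}.
\end{equation}

Let $f(y)=\log\phi(e^y)$. Since $\phi$ is increasing and concave with $\phi(0)=0$, we have $0\le f'\le1$. Put $s_L=(f(y_0)-f(y_0-L))/L\in[0,1]$. Uniformly for bounded $v$,
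\[
\frac1L\int_{y_0-L}^{y_0}\big(f(y+v)-f(y)\big)\,dy=vs_L+O(1/L).
\]
Divide \eqref{super} by $\phi(u)$, average over $y=\log u\in[y_0-L,y_0]$, and apply Jensen's inequality to this average. Letting $L\to\infty$ along a subsequence, we find $t_\ep\in[0,2]$ with
\[
1\ge(1-\ep)\int_\ep^1(x/r)^{t_\ep}\,\nu(dx).
\]
Now let $\ep\downarrow0$ along a subsequence. By Fatou's lemma, $m(t)\le r^t$ for some $t\in[0,2]$. We have $m(0)=\infty$, and $m(t)\ge1>r^t$ for $0<t\le1$. So $t\in(1,2]$, and then $r\ge r_\alpha$. This is a contradiction.

Consequently there is a $\delta>0$ with $\P(\kappa V>\delta)\ge\delta$ for all small $\eta$.

\textbf{Step 3: $\kappa V$ is bounded below.} Count the vertices $u\to o$ that satisfy
\[
x_u>\ep,\qquad\eta+\sum_j(\zeta'_{uj})^2h_{uj}\le N\kappa,\qquad\kappa V_u>\delta.
\]
Their number is Poisson. By the definition of $Q$, its mean is at least
\[
\delta\,\E\big[\#\{j:\zeta_j>\ep\};\ U\le N\kappa\big]\ge\delta\big(\nu(\ep,1)-\ep^{-1}\P(U>N\kappa)\big).
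\]
The measure $\nu$ is infinite. So we can make this mean arbitrarily large, uniformly for small $\eta$, by choosing first $\ep$ and then $N$. By \eqref{rde}, a single such vertex gives $\kappa V\ge\ep^2/(N+r^2/\delta)$. Hence $\kappa V$ is bounded away from zero in probability. \qed

\subsection{Proof of Lemma \ref{div}}

Put $\delta=p'-p$, and for $0\le s\le1$ let $y=p+s\delta$. Since $\sup_{e,s}y_e<1$, the sum $\sum_e\delta_e^2/(1-y_e)$ is bounded in $s$. By Tonelli's theorem,
\[
\mathcal D(p,p')=\int_0^1\Big(\Sigma-\sum_e\frac{\delta_e^2}{1-y_e}\Big)ds,\qquad\Sigma=\sum_e\frac{\delta_e^2}{y_e}.
\]
In bounding the integrand we may assume $\Sigma<\infty$. Apply Lagrange's identity to the indices other than $e$, using $\sum_{i\ne e}\delta_i=-\delta_e$. It gives
\[
(1-y_e)\Sigma-\frac{\delta_e^2}{y_e}=\sum_{\{i,j\}\not\ni e}\frac{(\delta_iy_j-\delta_jy_i)^2}{y_iy_j}.
\]
Multiply by $y_e/(1-y_e)$ and sum over $e$. The left side becomes the integrand above. On the right, keep only the pair $\{f,g\}$, for which $\delta_fy_g-\delta_gy_f=p'_fp_g-p'_gp_f$. The integrand is therefore at least
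\[
(1-y_f-y_g)(p'_fp_g-p'_gp_f)^2\ge(1-s)(1-p_f-p_g)(p'_fp_g-p'_gp_f)^2.
\]
Integrating over $s$ finishes the proof. \qed

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bordenave, C., Caputo, P. and Chafa\"\i, D. (2012). Circular law theorem for random Markov matrices. \emph{Probab. Theory Related Fields} 152.
\item Bordenave, C., Caputo, P., Chafa\"\i, D. and Piras, D. (2017). Spectrum of large random Markov chains: heavy-tailed weights on the oriented complete graph. \emph{Random Matrices Theory Appl.} 6.
\item Bordenave, C. and Chafa\"\i, D. (2012). Around the circular law. \emph{Probab. Surv.} 9.
\item Bordenave, C., Chafa\"\i, D. and Garc\'\i a-Zelada, D. (2022). Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182.
\item Bordenave, C., Lelarge, M. and Salez, J. (2013). Matchings on infinite graphs. \emph{Probab. Theory Related Fields} 157.
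\item Bordenave, C., Qiu, Y. and Zhang, Y. (2020). Spectral gap of sparse bistochastic matrices with exchangeable rows. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56.
\item Chafa\"\i, D. (2010). The Dirichlet Markov ensemble. \emph{J. Multivariate Anal.} 101.
\item Coste, S. (2021). The spectral gap of sparse random digraphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57.
\item Coste, S. (2023). Sparse matrices: convergence of the characteristic polynomial seen from infinity. \emph{Electron. J. Probab.} 28.
\item Derrida, B. and Spohn, H. (1988). Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51.
\item Durrett, R. and Liggett, T. M. (1983). Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64.
\item Gao, J., Han, X., Pan, G. and Yang, Y. (2014). High dimensional correlation matrices: CLT and its applications. arXiv preprint. Journal version: \emph{J. R. Stat. Soc. Ser. B} 79 (2017).
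\item Goldberg, G. and Neumann, M. (2003). Distribution of subdominant eigenvalues of matrices with random rows. \emph{SIAM J. Matrix Anal. Appl.} 24.
\item Heilmann, O. J. and Lieb, E. H. (1972). Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25.
\item LePage, R., Woodroofe, M. and Zinn, J. (1981). Convergence to a stable distribution via order statistics. \emph{Ann. Probab.} 9.
\item Li, Y., Lin, Z., Liu, Y., Xie, J. and Zhao, H. (2026). Staircase phase transitions for the extreme eigenvalues of heavy-tailed sample correlation matrices. arXiv:2610.06731.
\item Lin, Z., Pan, G., Zhao, H. and Zhou, W. (2026). Phase transition for the smallest eigenvalue of high-dimensional sample correlation matrices. arXiv:2609.15731.
\item Metz, F. L., Neri, I. and Rogers, T. (2019). Spectral theory of sparse non-Hermitian random matrices. \emph{J. Phys. A} 52.
\item Pitman, J. and Yor, M. (1997). The two-parameter Poisson--Dirichlet distribution derived from a stable subordinator. \emph{Ann. Probab.} 25.
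\item Rogozin, B. A. (1961). An estimate for concentration functions. \emph{Theory Probab. Appl.} 6.
\item Rudelson, M. and Vershynin, R. (2008). The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218.
\item Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81.
\item Tao, T. and Vu, V. (2010). Random matrices: universality of ESDs and the circular law. \emph{Ann. Probab.} 38.
\item Vontobel, P. O. (2013). The Bethe permanent of a nonnegative matrix. \emph{IEEE Trans. Inform. Theory} 59.
\end{list}
}

\end{document}
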